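# Superelliptic Prym varieties over ℚ that are not isogenous to Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zarhin showed that certain Prym varieties of curves $y^p=f(x)$, with $f$ odd, are not *isomorphic* to Jacobians. We show that for every odd prime $p$ and every odd degree at least $2p+5$, almost all of these Prym varieties over $\mathbb Q$ are not even *isogenous* to Jacobians over $\mathbb C$. In particular, every dimension $g\ge5$ contains an absolutely simple abelian variety over $\mathbb Q$ that is not geometrically isogenous to a Jacobian.

## 1. Introduction

Let $p$ be an odd prime, and let $u(t)$ be a polynomial of degree $m$ with distinct nonzero roots. Put $f(x)=xu(x^2)$. The smooth projective curve $C_u\colon y^p=f(x)$ has the involution $\iota(x,y)=(-x,-y)$. Its Prym variety
$$P_u=(1-\iota)J(C_u)$$
has dimension $m(p-1)/2$ and carries an action of $\mathbb Z[\zeta_p]$. Endomorphisms, isomorphisms and isogenies are taken over $\mathbb C$ and need not respect polarizations.

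### Known results

Suppose that $f$ has Galois group $W(D_m)$ over a field containing $\zeta_p$. Zarhin proved that $\operatorname{End}(P_u)=\mathbb Z[\zeta_p]$ and that $P_u$ is not isomorphic to a Jacobian. He did this first for $p=3$ and $m\equiv5\pmod 6$ [Z1], and recently for all $p$ and $m\equiv-1\pmod{2p}$ [Z2]. His obstruction does not pass to isogenous varieties, on which $\zeta_p$ need not act.

Abelian varieties over $\overline{\mathbb Q}$ that are not isogenous to Jacobians exist in every dimension $g\ge4$. This was proved conditionally by Chai and Oort [CO] and unconditionally by Tsimerman [T]. Masser and Zannier [MZ] found examples over fields of degree at most $2^{16g^4}$. Their examples over $\mathbb Q$, notably for $g=4$, rely on unirationality of $\mathcal A_g$, which fails for $g\ge7$. Shankar and Tsimerman [ST] gave another construction over fields of bounded degree. I know of no earlier construction over $\mathbb Q$ in general dimension.

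Over $\mathbb C$, a very general Prym variety of a ramified double cover, of dimension at least 4, is not isogenous to a Jacobian [MP]. De Gaay Fortman and Schreieder [GS1] exclude all powers of very general abelian varieties of dimension at least 4, and of intermediate Jacobians of very general cubic threefolds. See [GS2] for examples over $\overline{\mathbb Q(t)}$. These results do not apply to the special families $P_u$.

### New results

Let $\mathcal U_m$ be the variety of monic polynomials of degree $m$ with distinct nonzero roots. Throughout, we assume that
$$m\ge p+2,\qquad d\ge1,\qquad d=1\ \text{ if }(p,m)=(3,5).$$
This includes every pair $(p,m)$ treated in [Z1, Z2]. Densities of rational points are taken with respect to height.

**Theorem A.** *Let $U\subset\mathbb P^N_{\mathbb Q}$ be open and let $\pi\colon U\to\mathcal U_m$ be a dominant morphism over $\mathbb Q$. For all $q$ in a subset of $U(\mathbb Q)$ of density one:*

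1. *$\operatorname{End}(P_{\pi(q)})=\mathbb Z[\zeta_p]$;*
2. *$P_{\pi(q)}^{\,d}$ is not isogenous to a Jacobian or to a product of Jacobians.*

One may take $U=\mathcal U_m$. One may also take the family
$$u=t^m+a_1t^{m-1}+\dots+a_{m-1}t+(-1)^mc^2 .$$
By Hilbert irreducibility, almost every $f$ in this family has Galois group $W(D_m)$. So, for almost all of Zarhin's examples in this family, "isomorphic" can be replaced by "isogenous".

Taking $p=3$ gives the following.

**Corollary.** *For every $g\ge5$ there is an absolutely simple abelian variety $A/\mathbb Q$ of dimension $g$ that is not isogenous over $\mathbb C$ to a Jacobian. If $g\ge6$ and $D$ is given, one can arrange that none of $A,A^2,\dots,A^D$ is isogenous to a product of Jacobians.*

The geometric input is the next theorem.

**Theorem B.** *For very general $u\in\mathcal U_m(\mathbb C)$, the variety $P_u^d$ is not isogenous to a product of Jacobians.*

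Theorem A does not certify any individual polynomial, and its set of density one may depend on $d$. For individual polynomials, we extend Zarhin's criterion.

**Theorem C.** *Assume $p\nmid 2m+1$. Let $K\subset\mathbb C$ contain $\zeta_p$ and the coefficients of $u$. Suppose that $\operatorname{Gal}(f/K)$ contains the subgroup $2^{m-1}\rtimes A_m$ of $W(D_m)$. Then $\operatorname{End}(P_u)=\mathbb Z[\zeta_p]$. If also $p\nmid m(2m+3)(4m+3)$, then $P_u$ is not isomorphic to a Jacobian.*

Both divisibility conditions hold when $m\equiv-1\pmod p$. Thus Theorem C contains the results of [Z1, Z2] quoted above.

### Method

To prove Theorem B, we degenerate $P_u$ to a variety isogenous to a product of two independently varying Prym varieties. Arakelov's finiteness theorem forces the lattice of any isogenous Jacobian to split accordingly. A trace computation shows that no lattice admits all the required splittings. Restricting isogenies by degeneration is also the strategy of [GS1], and the hyperelliptic locus needs separate care, as in [H].

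To prove Theorem A, we use homogeneous dynamics to show that a certain countable union of exceptional loci is closed. The use of Zywina's theorem follows [ST]. Combining large Galois orbits with equidistribution in an isogeny class is an idea found in [P].

We write $\mathcal T\subset\mathcal A_g$ for the closed Torelli locus. It is defined over $\mathbb Q$, and its points are the products of canonically polarized Jacobians.

## 2. Two families of Hodge structures

Besides $P_u$, we use the Prym variety $Q_u$ of $y^p=u(x^2)$ with respect to $(x,y)\mapsto(-x,y)$. In this section $j=\deg u$.

Let $\xi$ be a primitive $2p$-th root of unity, and put $\zeta=\xi^2$ and $E=\mathbb Q(\xi)$. Both curves are cyclic covers of degree $2p$ of the line with coordinate $t=x^2$. For $C_u$, the equation is $y^{2p}=tu(t)^2$.

Let $V$ be the rational first homology of the Prym variety. By Poincaré duality, it is the anti-invariant part of $H^1$ of the curve. Since the $x$-line has genus zero, only faithful characters of the covering group occur in $V$. Hence $V$ is the first cohomology of a rank one $E$-local system on the punctured $t$-line. Its local monodromies are $\zeta$ at the roots of $u$, $\nu$ at $0$, and $(\nu\zeta^j)^{-1}$ at $\infty$, where
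$$\nu=\xi\ \text{ for }P_u,\qquad \nu=-1\ \text{ for }Q_u.$$
None of these equals 1, so $\dim_EV=j$. The intersection form $\psi$ polarizes $V$ and induces complex conjugation on $E$. See [DM] for this standard description.

**Hodge numbers.** For $\sigma\colon E\to\mathbb C$, write $\sigma(\zeta)=e^{2\pi i\alpha}$ and $\sigma(\nu)=e^{2\pi i\beta}$ with $0<\alpha,\beta<1$. The eigenspaces of $E$ on holomorphic forms are
$$H_\sigma=\{h(t)\,t^{-\beta}u(t)^{-\alpha}dt:\deg h<r_\sigma\},\qquad r_\sigma=\lfloor j\alpha+\beta\rfloor. \tag{1}$$
We have $r_\sigma+r_{\bar\sigma}=j$. These two integers are the Hodge numbers of $V_\sigma=V\otimes_{E,\sigma}\mathbb C$.

**Kodaira–Spencer maps.** In a family of curves, the derivative $H^{1,0}\to H^{0,1}$ of the period map is the bilinear form $(\omega,\omega')\mapsto\langle\kappa,\omega\omega'\rangle$, where $\kappa$ is the Kodaira–Spencer class.

In our families, the classes $\kappa$ fill out the dual of the space of invariant quadratic differentials. These differentials are $h(t)\,dt^2/(tu(t))$ with $\deg h\le j-2$. So the Kodaira–Spencer maps of the Prym family are exactly the forms $\theta_\mu$, for $\mu\in(\mathbb C[t]_{\le j-2})^*$, given by
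$$\theta_\mu(h,h')=\mu(hh')\quad\text{on }H_\sigma\times H_{\bar\sigma}, \tag{2}$$
and by zero on all other pairs of eigenspaces.

**Braids.** Let $x_0,\dots,x_j$ be standard loops around $0$ and the roots of $u$. Let $\chi$ be the monodromy character. Then $V$ is the space of cocycles, $z(gh)=z(g)+\chi(g)z(h)$, modulo coboundaries. Normalizing $z(x_0)=0$ identifies $V$ with $E^j$, with coordinates $z_i=z(x_i)$ and basis $\mathbf e_i$.

Braids act through their action on the $x_i$, up to a deck transformation, which is a scalar. The half twist of roots $k$ and $k+1$ sends $x_k\mapsto x_kx_{k+1}x_k^{-1}$ and $x_{k+1}\mapsto x_k$. It therefore acts by
$$\eta(z)=z+\varphi(z)v,\qquad \varphi(z)=z_k-z_{k+1},\qquad v=-\zeta\mathbf e_k+\mathbf e_{k+1}. \tag{3}$$
This is a pseudo-reflection of determinant $-\zeta$, with inverse $z\mapsto z+\zeta^{-1}\varphi(z)v$.

**Lemma 1.**

(a) *For $Q_u$ with $j\ge2$, the period map has rank $j-1$ everywhere. No power of the family has a nonzero isotrivial abelian subscheme, even after étale base change.*

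(b) *For $Q_u$ with $j\ge4$, some $\sigma$ satisfies $1\le r_\sigma<r_{\bar\sigma}$.*

(c) *For $P_u$, every $r_\sigma$ is positive.*

(d) *For $P_u$, and for $Q_u$ with $j\ge4$, let $\mathbf H$ be the identity component of the Zariski closure of the monodromy group. Then*
$$\mathbf H(\mathbb R)=\prod_{\{\sigma,\bar\sigma\}}\mathrm{SU}(r_\sigma,r_{\bar\sigma}).$$
*Every subgroup of finite index in the monodromy group has commutant $E$. In particular, a very general fibre has $\operatorname{End}^0=E$.*

*Proof.* (a) Here $\beta=1/2$. Taking $\alpha=(p-1)/(2p)$ gives $1\le r_\sigma\le j/2$. By (2), the map $\mu\mapsto\theta_\mu$ is injective, and the $\theta_\mu$ have no common kernel on $H_\sigma\oplus H_{\bar\sigma}$.

A nonzero isotrivial subscheme of a power would give, by projecting and taking its $E$-span, a nonzero $E$-stable isotrivial subscheme of the family. Its space of holomorphic forms would meet $H_\sigma\oplus H_{\bar\sigma}$ nontrivially and be killed by every $\theta_\mu$. This is impossible.

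(b) Choose $\alpha\in\frac1p\mathbb Z$ with $1/8<\alpha<3/8$. Then $1<j\alpha+1/2<j/2$.

(c) We have $m\alpha\ge m/p>1$.

(d) The group $\mathbf H$ is semisimple [D, 4.2.9]. Choose $\sigma$ with $r_\sigma r_{\bar\sigma}>0$, and suppose $V_\sigma=W\oplus W'$ as $\mathbf H$-modules. The projector onto $W$ is flat on a finite cover. By the theorem of the fixed part, its Hodge components are flat, so it commutes with all $\theta_\mu$.

When $\mu$ is evaluation at a point $t$, the operator $\theta_\mu$ has rank one on $V_\sigma$. After possibly exchanging $W$ and $W'$, it has image in $W$ and kills $W'$ for infinitely many $t$. These images span $V_\sigma^{0,1}$, and these kernels intersect in $V_\sigma^{0,1}$. Hence $W'\subset V_\sigma^{0,1}\subset W$, and $W'=0$.

An irreducible semisimple Lie subalgebra of $\mathfrak{gl}_j$, normalized by a pseudo-reflection of determinant different from $\pm1$, equals $\mathfrak{sl}_j$ [K, Theorem 1.4]. By (3), $\operatorname{Lie}\mathbf H_{\mathbb C}$ maps onto $\mathfrak{sl}(V_\sigma)$. By Galois conjugation, this holds for every $\sigma$.

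Choose one $\sigma$ from each conjugate pair. If the Lie algebra were smaller than $\prod\mathfrak{sl}(V_\sigma)$, Goursat's lemma would give a monodromy-equivariant isomorphism between two factors. But $\operatorname{Ad}\eta$ has eigenvalues $1,(-\sigma\zeta)^{\pm1}$ on $\mathfrak{sl}(V_\sigma)$, and these determine $\{\sigma,\bar\sigma\}$. So the Lie algebra is the full product, and invariance of $\psi$ determines its real form.

Finally, the $V_\sigma$ are pairwise non-isomorphic irreducible $\mathbf H$-modules, since $j\ge3$. This gives the commutant. ∎

## 3. A splitting theorem

A *Hankel form* on $H^0(\mathbb P^1,\mathcal O(n))$ is a form $(h,h')\mapsto\mu(hh')$, with $\mu$ a linear functional. For a hyperelliptic curve of genus $g$, the holomorphic forms are identified with $H^0(\mathbb P^1,\mathcal O(g-1))$. All its Kodaira–Spencer forms are then Hankel forms.

**Lemma 2.** *If a linear space of Hankel forms has nonzero common kernel $K$, then some member has kernel exactly $K$.*

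*Proof.* Let $Z$ be the base divisor of $K$. Two coprime binary forms of degree $e$ generate all forms of degree at least $2e-1$. It follows that
$$K\cdot H^0(\mathcal O(n))=H^0(\mathcal O(2n)(-Z)).$$
Thus every $\mu$ in the space factors through $R=H^0(\mathcal O_Z)\cong\prod_i\mathbb C[z]/(z^{n_i})$. Consequently $K$ is the kernel of the surjection $H^0(\mathcal O(n))\to R$, and the induced forms on $R$ have no common kernel.

For each local factor of $R$, some $\mu$ is therefore nonzero on its one-dimensional socle. A general $\mu$ is nonzero on all these socles. The kernel of its form on $R$ is an ideal containing no socle, so it is zero. ∎

Let $S_j$ be the space of ordered $j$-tuples of distinct nonzero complex numbers.

**Proposition 3.** *Let $j\ge4$ and $j'\ge2$. Let $X_1\to S_j$ and $X_2\to S_{j'}$ be connected finite étale covers, and let $A/X_1$ and $B/X_2$ be the pullbacks of the families $Q_u$. Let $\mathcal J$ be a principally polarized abelian scheme over $X_1\times X_2$, isogenous to $A^d\times B^d$, with all fibres in $\mathcal T$. Then the projector onto $A^d$ preserves the integral homology of $\mathcal J$.*

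*Proof.* After passing to finite étale covers, all endomorphisms of the very general fibres of $A$ and $B$ extend over $X_1$ and $X_2$. Call $x=(x_1,x_2)$ *typical* if
$$\operatorname{End}^0(\mathcal J_x)=\operatorname{End}^0(A^d/X_1)\times\operatorname{End}^0(B^d/X_2).$$

*Step 1. Every irreducible closed subset $D$ of codimension at most one that dominates both factors contains a typical point.*

Choose $x\in D$ such that $A_{x_1}$ and $B_{x_2}$ have no extra endomorphisms. A component $F$ of $D\cap(X_1\times\{x_2\})$ through $x$ has dimension at least $j-1\ge3$. At its very general point, $A$ has endomorphism algebra $E$ and is simple.

Only countably many polarized abelian varieties are isogenous to factors of $B_{x_2}$. By Lemma 1(a), the fibres of the period map of $A$ have dimension one. Hence $A$ and $B$ have no common isogeny factor at a very general point of $F$. Such a point is typical.

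*Step 2. Reduction to one factor.*

Decompose a typical fibre into indecomposable principally polarized factors. This decomposition extends to $\mathcal J$, and its factors are indecomposable at every typical point. Their fibres lie in $\mathcal T$, by uniqueness of such decompositions.

Each factor is isogenous to $A^a\times B'$, where $B'$ is an abelian subscheme of $B^d$ over $X_2$. It suffices to show that $a=0$ or $B'=0$. Suppose both are nonzero, and replace $\mathcal J$ by this factor.

Let $\Sigma\subset X_1\times X_2$ be the closed set where $\mathcal J_x$ is decomposable or is a hyperelliptic Jacobian.

*Step 3. No component of $\Sigma$ of codimension at most one dominates both factors.*

Suppose $D$ is such a component. By Step 1, its general point gives a hyperelliptic Jacobian. Near a general $x\in D$, the restriction $\mathcal J|_D$ is therefore étale locally the Jacobian of a family of hyperelliptic curves. Put
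$$T'=T_xD\cap(T_{x_1}X_1\oplus0).$$
The Kodaira–Spencer maps of vectors in $T'$ form a linear space of Hankel forms. They all kill the holomorphic forms of $B'$. By Lemma 2, one of them has kernel equal to their common kernel.

The kernel of a Kodaira–Spencer map is unchanged by isogeny and does not depend on the polarization. We may therefore compute it using (2). The vectors of $T'$ give a subspace $M\subset(\mathbb C[t]_{\le j-2})^*$ of codimension at most one.

Take $\sigma$ as in Lemma 1(b), and write $r=r_\sigma$ and $r'=r_{\bar\sigma}$. Work on $H_{\bar\sigma}=\mathbb C[t]_{<r'}$ in one copy of $A$. Each $\theta_\mu$ has kernel of dimension at least $r'-r>0$ there. The common kernel there is
$$\{h:\ h\cdot\mathbb C[t]_{<r}\subset M^\perp\},\qquad \dim M^\perp\le1 .$$
If $r\ge2$, this space is zero. If $r=1$, it has dimension at most one, whereas $r'-r=j-2\ge2$. In both cases, every individual kernel is larger than the common kernel. This is a contradiction.

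*Step 4. Finiteness.*

By Step 3, we may shrink $X_1$ and $X_2$ so that $\Sigma$ has codimension at least two. Shrink $X_1$ further so that every fibre of $\Sigma\to X_1$ has codimension at least two in $X_2$.

Choose a smooth connected locally closed curve $Y\subset X_1$ on which $A$ is not isotrivial. The set $\Sigma\cap(Y\times X_2)$ has dimension less than $\dim X_2$. After shrinking $X_2$, it is empty.

All fibres over $Y\times X_2$ are now Jacobians of smooth non-hyperelliptic curves. With level 3 structure, the Torelli map on this locus is an étale double cover of a locally closed subvariety [OS]. So $\mathcal J$ becomes the Jacobian of a smooth family of curves on a finite étale cover of $Y\times X_2$. Such a cover is dominated by a product of finite étale covers, by which we replace $Y$ and $X_2$.

Each $x_2\in X_2$ now gives a non-isotrivial smooth family of curves of fixed genus at least 2 over the fixed curve $Y$. By Arakelov's theorem [A], there are only finitely many such families. For fixed $y\in Y$, the varieties $\mathcal J_{(y,x_2)}$ thus fall into finitely many isomorphism classes. Hence $B'$ is isotrivial, contrary to Lemma 1(a). ∎

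## 4. Proof of Theorem B

From now on, $V$ belongs to the family $P_u$. A point $s$ of the universal cover of $\mathcal U_m(\mathbb C)$ gives an $E$-linear complex structure $J_s$ on $V_{\mathbb R}$. Extend $J_s$, $\psi$ and the monodromy action diagonally to $V^d$.

A *model* is a pair $M=(\Lambda,a)$ with the following properties:

- $\Lambda\subset V^d$ is a lattice;
- $a\in\mathrm M_d(E)$ is Hermitian and totally positive definite;
- $\psi(a\,\cdot,\cdot)$ is integral and unimodular on $\Lambda$.

We do not require $\Lambda$ to be stable under $\zeta$. There are countably many models, and each gives principally polarized abelian varieties
$$A_M(s)=\bigl(V^d_{\mathbb R}/\Lambda,\ J_s,\ \psi(a\,\cdot,\cdot)\bigr).$$
If $\operatorname{End}^0(P_s)=E$, then every principally polarized variety isogenous to $P_s^d$ has this form. A monodromy element $\gamma$ acts on models by $\gamma M=(\gamma\Lambda,a)$.

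Theorem B follows from Lemma 1(d) and the next proposition.

**Proposition 4.** *For every model $M$, the closed analytic set $Z_M=\{s:A_M(s)\in\mathcal T\}$ is a proper subset of the universal cover.*

Suppose that $Z_M$ is the whole universal cover. Applying deck transformations, the same holds for every $Z_{\gamma M}$. We derive a contradiction.

### 4.1. The case $(p,m)\ne(3,5)$

Put $k=4$ if $p=3$, and $k=(p-1)/2$ otherwise. Then $p$ divides $2k+1$. Both $k$ and $m-k$ are at least 2, and one of them is at least 4.

**A degeneration.** Over
$$W=\{(a,b,\varepsilon)\in S_k\times S_{m-k}\times\mathbb C:\ \varepsilon^2a_i\ne b_l\ \text{ for all }i,l\},$$
consider $u=\prod_i(t-\varepsilon^2a_i)\prod_l(t-b_l)$. In the coordinates $w=\varepsilon/x$ and $y_1=y/x^{(2k+1)/p}$, the curve $C_u$ becomes
$$xw=\varepsilon,\qquad y_1^p=\prod_i(1-a_iw^2)\prod_l(x^2-b_l).$$
Since $(2k+1)/p$ is odd, the involution is $\iota(x,w,y_1)=(-x,-w,y_1)$.

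These equations define a family of nodal curves over all of $W$. Indeed, it is a cyclic cover of the family $xw=\varepsilon$ in $\mathbb P^1\times\mathbb P^1$, branched along disjoint étale multisections that avoid the node.

At $\varepsilon=0$, the two components are
$$y_1^p=c\prod_i(w^2-a_i^{-1})\qquad\text{and}\qquad y_1^p=\prod_l(x^2-b_l),$$
where $c$ is an invertible function of $(a,b)$. They meet at $p$ nodes.

The involution preserves both components and fixes every node. It therefore acts trivially on the toric part of $\operatorname{Pic}^0$. So the identity component of $\ker(1+\iota)$ is an abelian scheme over $W$ extending $P_u$. After adjoining $c^{1/p}$, its restriction to $\varepsilon=0$ is isogenous to the product of the families $Q$ of degrees $k$ and $m-k$.

Choose a base point with $\varepsilon>0$ small and
$$0<\varepsilon^2a_1<\dots<\varepsilon^2a_k<b_1<\dots<b_{m-k}.$$
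Transport to $\varepsilon=0$ gives a decomposition $V=V_1\oplus V_2$.

Each model $\gamma M$ defines a principally polarized abelian scheme on a finite étale cover of $W$. Its fibres lie in $\mathcal T$ for $\varepsilon\ne0$. Since $\mathcal T$ is closed, they also lie in $\mathcal T$ for $\varepsilon=0$. Apply Proposition 3 over $\varepsilon=0$, after passing to a product of finite étale covers. We obtain:

$$\text{The projectors onto $V_1^d$ and $V_2^d$ preserve every lattice }\gamma\Lambda. \tag{4}$$

**The projectors.** The half circle from $\varepsilon$ to $-\varepsilon$ maps to a loop in $\mathcal U_m$. This loop is the full twist of $0$ and the first $k$ roots. Its two end fibres are identified by
$$(x,w,y_1,\varepsilon)\mapsto(x,-w,y_1,-\varepsilon).$$
At $\varepsilon=0$, this map acts as $-1$ on $V_1$ and as $+1$ on $V_2$. So $V_1$ and $V_2$ are the eigenspaces of the full twist.

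The full twist conjugates $x_0,\dots,x_k$ by $\delta=x_0\cdots x_k$ and fixes the other loops. We have $\chi(\delta)=\xi^{2k+1}=-1$, and hence
$$z(\delta x_i\delta^{-1})=(1-\chi(x_i))z(\delta)-z(x_i).$$
After subtracting a coboundary, the twist acts, up to a scalar, as $1-2e$, where
$$e(z)=(z_1,\dots,z_k,\ell(z),\dots,\ell(z)),\qquad
\ell(z)=\frac{1-\zeta}{2}\sum_{i=1}^k\xi\zeta^{i-1}z_i .$$
The operator $e$ is an idempotent of rank $k$, so it is one of the two projectors.

**A non-integral trace.** Let $\eta$ be the half twist (3) of roots $k$ and $k+1$. By (4), both $e$ and $\eta e\eta^{-1}$ preserve $\Lambda$. The eigenvalues of their product are therefore algebraic integers.

Since $\xi\zeta^k=-1$, we have $\ell(v)=(1-\zeta)/2$. Thus
$$c_0:=\varphi(ev)=-\zeta-\frac{1-\zeta}{2}=-\frac{1+\zeta}{2}.$$
The formulas for $\eta$ and $\eta^{-1}$ give
$$\operatorname{tr}_E(e\eta e\eta^{-1}\mid V)
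=k+(1+\zeta^{-1})c_0+\zeta^{-1}c_0^2
=k-\frac{(1+\zeta)^2}{4\zeta}.$$
As $p$ is odd, $1+\zeta$ is a unit. This trace is therefore not an algebraic integer, a contradiction.

### 4.2. The case $(p,m,d)=(3,5,1)$

Here the Hodge numbers are $1$ and $4$, and the polarization of the model is a rational multiple of $\psi$. At a very general point, $A_M(s)$ has endomorphism algebra $E$. It is therefore the Jacobian of a smooth curve $C$ of genus 5. Locally near this point, the family $A_M$ comes from a family of curves.

Choose bases $\omega_0$ and $\omega_1,\dots,\omega_4$ of the two eigenspaces of holomorphic forms. Let $I_2$ be the space of quadrics containing the canonical image of $C$. Every Kodaira–Spencer form annihilates $I_2$. By (2), every member of $I_2$ has the shape
$$c\,\omega_0^2+q(\omega_1,\dots,\omega_4). \tag{5}$$
Let $S\subset\mathbb P^4$ be the zero locus of $I_2$. Its projection from $(1:0:0:0:0)$ lies on at least $\dim I_2-1$ independent quadrics of $\mathbb P^3$. The classical description of canonical curves leaves three cases.

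- **$C$ is hyperelliptic.** Then $S$ is a rational normal quartic and $\dim I_2=6$. But an irreducible nondegenerate curve in $\mathbb P^3$ lies on at most three independent quadrics.
- **$C$ is trigonal.** Then $S$ is a smooth cubic scroll and $\dim I_2=3$. Since $S$ is not a cone, its projection is an irreducible nondegenerate surface. Such a surface cannot lie on two independent quadrics.
- **$C$ is neither.** Then $S=C$. By (5), the map $\omega_0\mapsto-\omega_0$ gives an involution of $C$. It acts on $J(C)$ as an involution different from $\pm1$, contrary to $\operatorname{End}^0J(C)=E$.

This proves Proposition 4 and Theorem B. ∎

## 5. Proof of Theorem A

We use three published results.

**(Z)** [Zy, Theorem 1.1] Let $A$ be an abelian scheme over a nonempty open subset $U\subset\mathbb P^N_{\mathbb Q}$. There is a constant $C$ such that, for $q\in U(\mathbb Q)$ in a set of density one, the adelic Galois image of $A_q$ has index at most $C$ in the adelic image of $\pi_1^{\text{ét}}(U)$.

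For the other two, let $G=\mathrm{Sp}_{2n}(\mathbb R)$ and $\mathcal X=G/\mathrm{Sp}_{2n}(\mathbb Z)$. Let $\Gamma_0\subset G$ be a finitely generated discrete subgroup whose Zariski closure is connected and semisimple with no compact factor.

**(EM)** [EM, §2] If $\Gamma_0$ lies in no proper parabolic subgroup of $G$, then some compact subset of $\mathcal X$ meets every $\Gamma_0$-orbit. This is a consequence of the uniform recurrence of random walks proved there.

**(BQ)** [BQ, Theorem 1.5] Let $Y_i$ be finite $\Gamma_0$-orbits meeting a fixed compact set. After passing to a subsequence, their uniform probability measures converge to a homogeneous probability measure, with support $Y$ say. Moreover, for all large $i$, we have $Y_i\subset l_iY$ for some $l_i$ in the centralizer of $\Gamma_0$ in $G$.

Pull the Prym family back to $U$. Let $\widetilde U$ be the universal cover of $U(\mathbb C)$, and let $\Gamma\subset\mathrm{GL}(V)$ be the monodromy group. Since $\pi$ is dominant, $\Gamma$ has finite index in the monodromy group over $\mathcal U_m$. Dominance also implies that each $Z_M$ pulls back to a proper closed analytic subset of $\widetilde U$, which we again call $Z_M$.

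Take $C$ from (Z). Let $\Gamma_0$ be the intersection of $\Gamma\cap\mathbf H$ with all subgroups of $\Gamma$ of index at most $C(p-1)$. Since $\Gamma$ is finitely generated, $\Gamma_0$ is normal of finite index. Its Zariski closure is $\mathbf H$. Define
$$\mathcal B=\bigcup_M\ \bigcap_{\gamma\in\Gamma_0}Z_{\gamma M}\ \subset\widetilde U .$$
This set is invariant under deck transformations.

**Lemma 5.** *Let $q$ satisfy the bound in (Z), and let $s\in\widetilde U$ lie above $q$. Put $P=P_{\pi(q)}$. Then $\operatorname{End}(P)=\mathbb Z[\zeta_p]$. If $P^d$ is isogenous to a product of Jacobians, then $s\in\mathcal B$.*

*Proof.* Use $s$ to identify $H_1(P,\mathbb Z)$ with a lattice $\Lambda_0\subset V$. The image of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q(\zeta_p))$ in $\mathrm{GL}(\Lambda_0\otimes\widehat{\mathbb Z})$ meets $\Gamma$ in a subgroup of index at most $C(p-1)$. It therefore contains $\Gamma_0$.

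Every endomorphism of $P$ is defined over a number field, so it commutes with a subgroup of finite index in $\Gamma_0$. Lemma 1(d) gives $\operatorname{End}^0(P)=E$. Since $\mathbb Z[\zeta_p]$ is the maximal order, the first assertion follows.

If $P^d$ is isogenous to a product of Jacobians, then $A_M(s)\in\mathcal T$ for some model $M=(\Lambda,a)$. Rescaling, we may assume $\Lambda\supset\Lambda_0^d$. Then $A_M(s)$ is the quotient of $P^d$ by the finite subgroup $\Lambda/\Lambda_0^d$. The pullback of its polarization to $P^d$ is given by $a\in\mathrm M_d(E)$, so it is defined over $\mathbb Q(\zeta_p)$.

Given $\gamma\in\Gamma_0$, choose a Galois automorphism over $\mathbb Q(\zeta_p)$ acting as $\gamma$ on torsion points. It carries the polarized variety $A_M(s)$ to $A_{\gamma M}(s)$. Since $\mathcal T$ is defined over $\mathbb Q$, we get $s\in Z_{\gamma M}$. ∎

A countable union of proper analytic subsets can contain every rational point. The next lemma rules this out for $\mathcal B$.

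**Lemma 6.** *The set $\mathcal B$ is closed in $\widetilde U$.*

*Proof.* Put $G=\mathrm{Sp}(V^d_{\mathbb R},\psi)$. Identify $\mathcal X$ with the space of lattices in $V^d_{\mathbb R}$ on which $\psi$ is integral and unimodular. The set
$$\mathcal Z=\{(s,x)\in\widetilde U\times\mathcal X:\ (V^d_{\mathbb R}/x,\ J_s,\ \psi)\in\mathcal T\}$$
is closed.

By Lemma 1(c) and (d), $\mathbf H(\mathbb R)$ has no compact factor, and the commutant of $\Gamma_0$ on $V^d_{\mathbb R}$ is $\mathrm M_d(E\otimes\mathbb R)$. This has two consequences.

First, the centralizer $L$ of $\Gamma_0$ in $G$ commutes with every $J_s$. Hence
$$(s,x)\in\mathcal Z,\ \ l\in L\quad\Longrightarrow\quad(s,lx)\in\mathcal Z. \tag{6}$$

Second, every $\Gamma_0$-invariant subspace is the image of a Hermitian idempotent in $\mathrm M_d(E\otimes\mathbb R)$. It is therefore nondegenerate for $\psi$. So $\Gamma_0$ preserves no nonzero isotropic subspace and lies in no proper parabolic subgroup. Both (EM) and (BQ) apply.

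Let $s_i\in\mathcal B$ converge to $s$. Choose models $M_i=(\Lambda_i,a_i)$ with $s_i\in Z_{\gamma M_i}$ for all $\gamma\in\Gamma_0$. The positive Hermitian square root $\sqrt{a_i}\in\mathrm M_d(E\otimes\mathbb R)$ commutes with $\Gamma_0$ and with all the complex structures. Put
$$x_i=\sqrt{a_i}\,\Lambda_i\in\mathcal X,\qquad Y_i=\Gamma_0x_i .$$
The orbit $Y_i$ is finite, because $\Lambda_i$ is commensurable with the $\Gamma$-stable lattice $\Lambda_0^d$. For every $s'\in\widetilde U$, we have
$$s'\in\bigcap_{\gamma\in\Gamma_0}Z_{\gamma M_i}\quad\Longleftrightarrow\quad\{s'\}\times Y_i\subset\mathcal Z. \tag{7}$$

By (EM), the orbits $Y_i$ meet a fixed compact set. Pass to a subsequence and take $Y$ as in (BQ). Every point of $Y$ is a limit of points $y_i\in Y_i$. Since $(s_i,y_i)\in\mathcal Z$ and $\mathcal Z$ is closed, we obtain $\{s\}\times Y\subset\mathcal Z$.

For large $i$, we have $Y_i\subset l_iY$ with $l_i\in L$. By (6), $\{s\}\times Y_i\subset\mathcal Z$. By (7), $s\in\mathcal B$. ∎

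We can now finish the proof of Theorem A. The image of $\mathcal B$ in $U(\mathbb C)$ is closed. Locally it is contained in countably many proper complex analytic subsets, so its intersection with $U(\mathbb R)$ has Lebesgue measure zero. Adding $(\mathbb P^N\setminus U)(\mathbb R)$ gives a compact null subset of $\mathbb P^N(\mathbb R)$.

Rational points ordered by height equidistribute in $\mathbb P^N(\mathbb R)$ for an absolutely continuous measure. Those in a compact null set therefore have density zero. Theorem A now follows from (Z) and Lemma 5. ∎

## 6. Proof of Theorem C

Write $P=P_u$, $n=2m+1$ and $\lambda=1-\zeta$. We use Zarhin's method of studying Galois-stable subalgebras modulo $\lambda$.

Since $p\nmid n$, the module $J(C_u)[\lambda]$ is the space of $\mathbb F_p$-valued functions of sum zero on the roots of $f$; see [S] and [Z2, §3]. Taking the $(-1)$-eigenspace of $\iota$ identifies $P[\lambda]$ with the odd functions. This is the signed permutation module $\mathbb F_p^m$.

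**The centralizer of $E$.** Let $R$ be the centralizer of $\zeta$ in $\operatorname{End}(P)$. Then $\bar R=R/\lambda R$ embeds in $\mathrm M_m(\mathbb F_p)$ as a unital subalgebra normalized by $2^{m-1}\rtimes A_m$. Its dimension is $\dim_ER_{\mathbb Q}$.

Let $E_{ij}$ denote the matrix units. Since $m\ge5$, the group $2^{m-1}$ acts by distinct characters on the diagonal algebra and on the planes $\langle E_{ij},E_{ji}\rangle$. If $\bar R$ is not diagonal, it therefore meets one of these planes.

By double transitivity, it then contains an element $aE_{ij}+bE_{ji}$ with $a\ne0$ for each ordered pair $(i,j)$. Multiplying such elements for $(i,j)$ and $(j,l)$, with $i,j,l$ distinct, gives a nonzero multiple of $E_{il}$. Hence $\bar R=\mathrm M_m(\mathbb F_p)$ and $R_{\mathbb Q}=\operatorname{End}_E(V)$. This forces $r_\sigma\in\{0,m\}$, contrary to Lemma 1(c).

Thus $\bar R$ is diagonal. Since $A_m$ is primitive, $\bar R$ is either the scalars or the full diagonal algebra.

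Suppose it is the full diagonal algebra. Lifting idempotents gives $R\otimes\mathbb Z_p\cong\mathbb Z_p[\zeta]^m$. So $R_{\mathbb Q}$ is a commutative étale $E$-algebra of degree $m$. The absolute Galois group of $K$ acts on it by $E$-automorphisms, and permutes its $m$ geometric points through a group containing $A_m$.

An automorphism fixing one geometric point of a field factor fixes all geometric points of that factor. A point stabilizer in $A_m$ fixes no second point. Therefore $R_{\mathbb Q}=E^m$, and its primitive idempotents are Galois conjugate over $K$. They consequently have equal ranks on each $\zeta$-eigenspace of $\operatorname{Lie}P$. This gives $m\mid r_\sigma$, again contrary to Lemma 1(c). We conclude that $R_{\mathbb Q}=E$.

**The endomorphism ring.** The centre $F$ of $\operatorname{End}^0(P)$ is now a subfield of $E$, so $\operatorname{End}^0(P)$ is simple. By the Skolem–Noether theorem, the function $\sigma\mapsto r_\sigma$ is invariant under $\operatorname{Gal}(E/F)$.

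For $\sigma(\xi)=e^{\pi i/p}$, formula (1) gives $r_\sigma=\lfloor n/(2p)\rfloor$. Every other embedding has
$$m\alpha+\beta>\frac{2m}{p}>\frac{n}{2p}+1 .$$
So $r_\sigma$ has a unique minimum, which forces $F=E$. Hence $\operatorname{End}^0(P)=E$ and $\operatorname{End}(P)=\mathbb Z[\zeta_p]$.

**Jacobians.** Suppose $P\cong J(C)$. The Rosati involution on $E$ is complex conjugation, so $\zeta$ preserves the canonical polarization. By Torelli's theorem, it comes from an automorphism of $C$ of order $p$. The quotient has genus zero, and the Hurwitz formula gives $m+2$ branch points.

Index the embeddings by $a\in\mathbb F_p^\times$, with $\sigma(\xi)=-e^{2\pi ia/p}$. Put $B(x)=\{x\}-1/2$, where $\{x\}$ is the fractional part. For $c\in\mathbb F_p^\times$, let $[c]$ be the function $a\mapsto B(ca/p)$. The Chevalley–Weil formula for $C$ gives
$$r_\sigma-m/2=[c_1]+\dots+[c_{m+2}] \tag{8}$$
for some $c_i\in\mathbb F_p^\times$.

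On the other hand, (1) gives
$$r_\sigma-m/2=mB(2a/p)+B(a/p+1/2)+B(-na/p+1/2).$$
Using $B(x+1/2)=B(2x)-B(x)$, we obtain
$$r_\sigma-m/2=(m+1)[2]+[-1]+[-2n]+[n]. \tag{9}$$

We have $[-c]=-[c]$. The functions $[1],\dots,[(p-1)/2]$ are linearly independent, because the Bernoulli numbers $B_{1,\chi}$ of odd Dirichlet characters are nonzero.

If $p\nmid m(2m+1)(2m+3)(4m+3)$, no two of $2,-1,-2n,n$ are opposite modulo $p$. The absolute values of the coefficients of (9) in this basis then sum to $m+4$. In (8) they sum to at most $m+2$. This contradiction proves Theorem C. ∎
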